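\documentclass[final,leqno]{siamltex704}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\def\tb{{|\hspace{-.02in}|\hspace{-.02in}|}}
\def\R{{\mathbb R}}
\def\A{{\mathcal A}}
\def\K{{\mathcal K}}
\def\Ha{{\mathcal H}^1}
\def\be{{\mathbf e}}
\def\bbeta{{\boldsymbol\beta}}
\def\rin{\rho^{\rm in}}
\def\rsh{\rho^{\rm sh}}
\def\rout{\rho^{\rm out}}
\newtheorem{algorithm}{Primal-Dual Algorithm}[section]

\title{A primal-dual approach to the identifiability of rough diffusion coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article answers the question of whether a scalar diffusion coefficient $a$, bounded above and below, is determined by the solution $u\in H^1_0(\Omega)$ of $-\nabla\cdot(a\nabla u)=f$ when $f$ is positive. The equation is read as a transport problem for $a$ in ultra-weak form, and the coercivity argument of earlier work is abandoned. In two dimensions, a pairing of the primal equation with its dual shows that every measurable coefficient is identifiable, on every bounded open set. In three or more dimensions the answer is negative, and the critical H\"older exponent is $1/4$. Uniqueness holds in $C^\alpha$ for $\alpha>1/4$. For every $\alpha<1/4$, infinitely many coefficients in $C^\alpha$ can share one solution, even for $f=1$ in a ball. A primal-dual finite element scheme is shown to converge strongly to every identifiable coefficient.
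\end{abstract}

\begin{keywords}
coefficient identification, transport equation, primal-dual method, weak regularity, non-uniqueness, convex integration.
\end{keywords}

\begin{AMS}
Primary, 35R30, 35A02; Secondary, 35J25, 35F05, 65N21
\end{AMS}

\section{Introduction}
The subject of this paper is the recovery of a diffusion coefficient from one interior measurement. The model problem seeks a function $a$ such that
\begin{equation}\label{model}
\begin{split}
-\nabla\cdot(a\nabla u)&=f\qquad\text{in }\Omega,\\
u&=0\qquad\text{on }\partial\Omega,
\end{split}
\end{equation}
where $\Omega\subset\R^d$, $d\ge2$, is a bounded open set, and both $f\in L^2(\Omega)$ and $u\in H^1_0(\Omega)$ are given. The unknown belongs to
$$
\A=\{a\in L^\infty(\Omega):\ a_-\le a\le a_+\},\qquad 0<a_-<a_+<\infty .
$$
Write $u_a$ for the weak solution of \eqref{model} with coefficient $a$. The identifiability problem asks whether $u_a=u_b$ implies $a=b$ when $f$ is positive.

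Problem \eqref{model} models the determination of the permeability of an aquifer from the hydraulic head, and it is a standard example in the theory of inverse problems. Richter \cite{richter} treated it as a hyperbolic equation for $a$ and integrated along the characteristics. Further uniqueness and stability results, under various conditions on the data, are due to Alessandrini \cite{aless}, Chicone and Gerlach \cite{cg}, and Ito and Kunisch \cite{ik}. Finite element reconstructions were analyzed in \cite{falk,kl,jz}.

The existing theory needs regularity of the coefficients. The work closest to ours is that of Bonito, Cohen, DeVore, Petrova, and Welper \cite{bcdpw}. For strictly positive bounded $f$, they proved H\"older stability for coefficients in $\A\cap H^1(\Omega)$. They extended it to $H^s(\Omega)$ for certain $s\in(1/2,1)$, and they also treated piecewise constant coefficients. Bachmayr and Nguyen \cite{bn} allowed $f$ to change sign, again under smoothness assumptions on $a$. Both papers reach the whole class $\A$ only when $\Omega$ is an interval. To our knowledge, identifiability in $\A$, and even among the continuous members of $\A$, has remained open in every dimension $d\ge2$.

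Our objective is to settle this question. Our finite element scheme follows the primal-dual treatment of first-order transport by C.~Wang and J.~Wang \cite{ww}; see also Burman \cite{burman}. They apply the differential operator to the test function, so that the unknown needs no regularity, and they dispense with coercivity by coupling the primal equation with its homogeneous dual. In \cite{ww} this is a discretization principle, and uniqueness for the differential equation is a hypothesis. A homogeneous dual equation also appears in our proof of uniqueness in the plane.

We outline the argument. With $\bbeta=\nabla u$, the coefficient solves the transport problem
\begin{equation}\label{primal}
(a,\bbeta\cdot\nabla\sigma)=(f,\sigma),\qquad\forall\sigma\in H^1_0(\Omega).
\end{equation}
The proof in \cite{bcdpw} is a coercivity argument with the test function $(a-b)u/a$, which requires derivatives of the coefficients. Consider instead the dual equation
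\begin{equation}\label{dual}
\bbeta\cdot\nabla\lambda=0 .
\end{equation}
Any function of a solution $\lambda$ can be inserted as a weight in \eqref{primal}. In the plane, the difference of two primal solutions supplies a dual solution, namely its stream function. The weights then split \eqref{primal} into one-dimensional problems. In higher dimensions there is no stream function. There we take test functions in harmonic coordinates for the reciprocal coefficient $1/a$, in which the convection vector has twice the H\"older exponent of $a$. Conversely, we construct one potential $u$ whose gradient lines perform shears at infinitely many scales, and for which \eqref{primal} has many solutions.

The following results are proved.
\begin{itemize}
\item If $d=2$ and $f\ne0$ a.e., then $u_a=u_b$ implies $a=b$ for all $a,b\in\A$ (Theorem \ref{thm:2d}).
\item In any dimension, the same holds for bounded $f\neq0$ a.e.\ and locally $C^\alpha$ coefficients with $\alpha>1/4$ (Theorem \ref{thm:holder}).
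\item If $d\ge3$ and $\alpha<1/4$, uniqueness fails in $C^\alpha(\overline\Omega)$ for every smooth domain and every smooth positive $f$, at arbitrarily small contrast (Theorem \ref{thm:counter}).
\item A primal-dual finite element scheme recovers every identifiable coefficient in $L^2(\Omega)$, hence every $a\in\A$ when $d=2$ and $f\ne0$ a.e.\ (Theorem \ref{thm:conv}).
\end{itemize}
The endpoint $\alpha=1/4$ for $d\ge3$ is not decided here.

Several tools come from elsewhere. The reduction of planar transport to level curves, with the weak Sard property and the exclusion of triods, is due to Alberti, Bianchini, and Crippa \cite{abc}; see also \cite{bg}. The commutator argument is that of Constantin, E, and Titi \cite{cet}. The doubling of regularity is modeled on the known property of the pressure in the Euler equations; see \cite{cdr}. The counterexample is a convex integration scheme in the tradition of \cite{ds,ms}, and it uses alternating shears, as do \cite{av,ccs}. Non-uniqueness for general rough transport fields is well known \cite{depauw,cgsw}. The additional difficulty in \eqref{model} is that the field must be a gradient, while the source is prescribed and the solutions are positive and continuous.

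Section \ref{sec:err} reduces uniqueness to a local property of $a-b$. That property is established in Section \ref{sec:2d} for the plane and in Section \ref{sec:holder} for H\"older coefficients. Section \ref{sec:tech} prepares the building blocks of the counterexample, which is assembled in Section \ref{sec:counter}. The finite element scheme is studied in Section \ref{sec:alg}.

We write $(\cdot,\cdot)$ for the integral of a product over $\Omega$, $\|\cdot\|$ for the $L^2$ norm, and $\|\cdot\|_\infty$ for the supremum norm. The open ball of radius $r$ about $x$ is $B_r(x)$, and $B_r=B_r(0)$. The length measure is $\Ha$. The constant $C$ may change from line to line.

\section{Error Equation}\label{sec:err}
In Sections \ref{sec:err}--\ref{sec:holder}, let $a,b\in\A$ satisfy $u_a=u_b=u$, and set $\bbeta=\nabla u$ and $e=a-b$. By \eqref{primal},
\begin{equation}\label{erreq}
\nabla\cdot(e\bbeta)=0\qquad\text{in }\Omega .
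\end{equation}
We first examine the set where this equation degenerates.

\begin{lemma}\label{lem:crit}
One has $f=0$ a.e.\ on $\{\bbeta=0\}$.
\end{lemma}

\begin{proof}
Let $x$ be a density point of $\{\bbeta=0\}$ and a Lebesgue point of $f$ and $f^2$. Let $m(r)$ be the root mean square of $|\bbeta|$ on $B_r(x)$, and let $\theta(r)$ be the volume fraction of $\{\bbeta\ne0\}$ in this ball. Then $\theta(r)\to0$. Caccioppoli's inequality, the Sobolev--Poincar\'e inequality with exponent $2d/(d+2)$, and H\"older's inequality give
$$
m(r/2)\le C\theta(r)^{1/d}m(r)+Cr .
$$
For small $r$ the factor in front of $m(r)$ is at most $1/4$. Hence $m(r)\le Cr$ along a dyadic sequence $r\to0$. Testing \eqref{primal} with a mollifier supported in $B_r(x)$ now yields $|f(x)|\le C\limsup r^{-1}\theta(r)^{1/2}m(r)=0$ along this sequence.
\end{proof}

\begin{lemma}\label{lem:red}
Assume that every point of $\Omega$ has a neighborhood in which
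\begin{equation}\label{renorm}
\nabla\cdot(|e|\bbeta)=0
\end{equation}
in the sense of distributions. Then $a=b$ a.e.\ on $\{\bbeta\neq0\}$, and hence a.e.\ on $\{f\ne0\}$.
\end{lemma}

\begin{proof}
By a partition of unity and density, $(|e|,\bbeta\cdot\nabla\sigma)=0$ for all $\sigma\in H^1_0(\Omega)$. The choice $\sigma=u$ gives $(|e|,|\bbeta|^2)=0$. The last assertion follows from Lemma \ref{lem:crit}.
\end{proof}

\section{Uniqueness in Two Dimensions}\label{sec:2d}
Let $d=2$, and fix discs $B\Subset B'\Subset\Omega$. Meyers' theorem \cite{meyers} gives $u\in W^{1,p}(B')$ for some $p>2$, so $u$ is continuous there. By \eqref{erreq}, the field $e\bbeta$ has a stream function in $W^{1,p}(B')$. Multiplying it by a cutoff, we obtain a continuous, compactly supported $\lambda\in W^{1,p}(\R^2)$ with
\begin{equation}\label{stream}
\nabla^\perp\lambda:=(-\partial_2\lambda,\partial_1\lambda)=e\bbeta\qquad\text{in }B .
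\end{equation}
Thus $\lambda$ solves the dual equation \eqref{dual} in $B$. Put $E_t=\lambda^{-1}(t)$. We fix Borel representatives of all functions and use the coarea formula for continuous $W^{1,p}$ functions \cite{msz}:
\begin{equation}\label{coarea}
\int_{\R^2}g|\nabla\lambda|\,dx=\int_\R\int_{E_t}g\,d\Ha\,dt\qquad\text{for Borel }g\ge0 .
\end{equation}

\begin{lemma}[primal-dual pairing]\label{lem:pair}
For every bounded Borel function $\phi$ and every $\sigma\in H^1_0(B)\cap L^\infty(B)$,
\begin{equation}\label{pair}
\int_{B\cap\{\nabla\lambda\ne0\}}\phi(\lambda)\,(a\bbeta\cdot\nabla\sigma-f\sigma)\,dx=0 .
\end{equation}
\end{lemma}

\begin{proof}
For $\phi\in C^1(\R)$, test \eqref{primal} with $\phi(\lambda)\sigma$. The term containing $\phi'$ vanishes by \eqref{dual}, and so
\begin{equation}\label{pair0}
\int_B\phi(\lambda)\,(a\bbeta\cdot\nabla\sigma-f\sigma)\,dx=0 .
\end{equation}
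In other words, the image under $\lambda$ of a certain finite signed measure is zero. Therefore \eqref{pair0} holds for all bounded Borel $\phi$.

It remains to remove the critical set of $\lambda$. Let $S\subset\R$ be a Borel null set carrying the singular part of the image of $dx|_B$ under $\lambda$. Put
$$
G=B\setminus\lambda^{-1}(S),\qquad Z=G\cap\{\nabla\lambda=0\}.
$$
Replacing $\phi$ by $\phi1_{\R\setminus S}$ shows that \eqref{pair0} holds with $G$ in place of $B$. By \eqref{coarea}, $\nabla\lambda=0$ a.e.\ on $\lambda^{-1}(S)$. It is thus enough to show that $\bbeta=0$ and $f=0$ a.e.\ on $Z$.

Let $I,I'$ be bounded intervals, let $\psi(s)=|I\cap(-\infty,s)|$, and let $0\le\chi\in C_c^\infty(B)$. The choice $\sigma=\chi\psi(u)$, $\phi=1_{I'}$ gives
$$
\int_G1_I(u)1_{I'}(\lambda)\,\chi a|\bbeta|^2dx\le|I|\int_G1_{I'}(\lambda)\,|f\chi-a\bbeta\cdot\nabla\chi|\,dx=|I|\int_{I'}k(t)\,dt .
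$$
Here $k\in L^1(\R)$ exists by the choice of $S$, and it does not depend on $I,I'$. Consequently, the image of $1_G\chi a|\bbeta|^2dx$ under the map $(u,\lambda)$ is absolutely continuous on $\R^2$.

The Jacobian of $(u,\lambda)$ vanishes on $Z$. By the area formula, after a null set is discarded from $Z$, the image of $Z$ is a null set. Hence $\int_Z\chi a|\bbeta|^2dx=0$. Since $\chi$ is arbitrary, $\bbeta=0$ a.e.\ on $Z$. Lemma \ref{lem:crit} gives $f=0$ a.e.\ on $Z$.
\end{proof}

\begin{lemma}\label{lem:level}
For a.e.\ $t$, the set $E_t$ is compact, has finite length, and has the following properties.
\begin{itemize}
\item[(i)] Up to an $\Ha$-null set, $E_t$ is a countable disjoint union of rectifiable Jordan curves. Each curve is a connected component of $E_t$ and has an arc length parametrization $\gamma$ with $\gamma'=\nabla^\perp\lambda/|\nabla\lambda|$ a.e.
\item[(ii)] On each closed arc of such a curve that lies in $B$, the function $u\circ\gamma$ is absolutely continuous, and $(u\circ\gamma)'={\rm sgn}(e)|\bbeta|\ne0$ a.e.
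\item[(iii)] The function $(1+|\bbeta|^2+|f|)/|\nabla\lambda|$ is $\Ha$-integrable on $E_t\cap B$. For each curve $\Gamma$ in (i) and each $\sigma=\chi\psi(u)$ with $\chi\in C^1_c(B)$ and $\psi\in C^1(\R)$,
\begin{equation}\label{oncurve}
\int_{\Gamma\cap B}\frac{a\bbeta\cdot\nabla\sigma-f\sigma}{|\nabla\lambda|}\,d\Ha=0,
\end{equation}
where $\nabla\sigma$ stands for $\psi(u)\nabla\chi+\chi\psi'(u)\bbeta$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $E_t$ is compact for $t\ne0$. For a.e.\ $t$, formula \eqref{coarea} shows that $E_t$ has finite length, that $\nabla\lambda\ne0$ $\Ha$-a.e.\ on $E_t$, and that \eqref{stream} holds $\Ha$-a.e.\ on $E_t\cap B$. It also gives the integrability in (iii), and it identifies the rotated distributional gradient of $1_{\{\lambda>t\}}$ with $(\nabla^\perp\lambda/|\nabla\lambda|)\,\Ha|_{E_t}$.

This measure is therefore an integral $1$-cycle. Every such cycle is a countable sum of oriented Lipschitz Jordan curves whose lengths add up to its mass \cite[4.2.25]{federer}. The curves lie in the closed set $E_t$, cover it up to a null set, and have the stated tangent.

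A triod is a union of three arcs that meet only at a common endpoint. Any family of disjoint triods in the plane is countable \cite{moore}, so $E_t$ contains no triod for a.e.\ $t$. A component of $E_t$ is a continuum of finite length, and is thus arcwise connected. If it strictly contained a Jordan curve, it would contain a triod. This proves (i).

Let $u_j$ be mollifications of $u$. They converge uniformly on $B$, and
$$
\int_\R\int_{E_t\cap B}|\nabla u_j-\bbeta|\,d\Ha dt=\int_B|\nabla u_j-\bbeta||\nabla\lambda|\,dx\to0 .
$$
Along a subsequence, the inner integral tends to zero for a.e.\ $t$. Hence $u\circ\gamma$ is absolutely continuous with derivative $\bbeta\cdot\gamma'$, and (ii) follows from \eqref{stream}.

By \eqref{pair} and \eqref{coarea}, identity \eqref{oncurve} holds with $E_t$ in place of $\Gamma$, for each fixed $(\chi,\psi)$ and a.e.\ $t$. By separability, the exceptional set can be chosen independently of $(\chi,\psi)$. As a component of a compact set, $\Gamma$ is the intersection of a decreasing sequence of relatively open and closed sets $K_j\subset E_t$. Multiply $\chi$ by a smooth function equal to $1$ near $K_j$ and to $0$ near $E_t\setminus K_j$. Dominated convergence as $j\to\infty$ gives \eqref{oncurve}.
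\end{proof}

\begin{theorem}\label{thm:2d}
Let $\Omega\subset\R^2$ be a bounded open set and $f\in L^2(\Omega)$. If $a,b\in\A$ and $u_a=u_b$, then $a=b$ a.e.\ on $\{\nabla u_a\ne0\}$. In particular, $a\mapsto u_a$ is injective on $\A$ if $f\ne0$ a.e.
\end{theorem}

\begin{proof}
Fix a curve $\Gamma$ from Lemma \ref{lem:level} and a closed arc $I\subset\Gamma\cap B$. We claim that $u$ attains its maximum over $I$ at an endpoint. Otherwise, choose $s_0<s_1:=\max_Iu$ larger than the values of $u$ at both endpoints. The compact sets $I\cap\{u\ge s_0\}$ and $\overline{\Gamma\setminus I}$ are disjoint. Take $\chi\in C^1_c(B)$ equal to $1$ near the first and to $0$ near the second. Since $|\nabla\lambda|=|e||\bbeta|$, identity \eqref{oncurve} gives
$$
\int_I\psi'(u)\frac{a}{|e|}|\bbeta|\,d\Ha=\int_I\psi(u)\frac{f}{|\nabla\lambda|}\,d\Ha,\qquad\forall\psi\in C^1_c(s_0,\infty).
$$
By Lemma \ref{lem:level}(ii) and the one-dimensional area formula, this reads $\int\psi'A\,ds=\int\psi F\,ds$, where
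$$
A(s)=\sum_{x\in I,\ u(x)=s}\frac{a}{|e|}(x),\qquad F(s)=\sum_{x\in I,\ u(x)=s}\frac{f}{|\nabla\lambda||\bbeta|}(x).
$$
Both functions are integrable by Lemma \ref{lem:level}(iii). Thus $A$ agrees a.e.\ with a continuous function on $(s_0,\infty)$. But $A\ge a_-/a_+$ a.e.\ on $(s_0,s_1)$, whereas $A=0$ on $(s_1,\infty)$. This contradiction proves the claim.

The same argument applies to minima. Hence $u$ is monotone on every arc of $\Gamma\cap B$, and ${\rm sgn}(e)$ is a.e.\ constant on each component of $\Gamma\cap B$. It follows that
$$
\int_{\Gamma\cap B}{\rm sgn}(e)\,\frac{\nabla^\perp\lambda}{|\nabla\lambda|}\cdot\nabla\chi\,d\Ha=0,\qquad\forall\chi\in C^\infty_c(B).
$$
Sum over the curves and integrate in $t$. By \eqref{coarea} and \eqref{stream}, the result is \eqref{renorm} in $B$, and Lemma \ref{lem:red} applies.
\end{proof}

\section{Uniqueness for H\"older Coefficients}\label{sec:holder}
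Let $d\ge2$, $f\in L^\infty(\Omega)$, and $a\in C^\alpha_{loc}(\Omega)$ with $0<\alpha<1/2$. Schauder theory for equations in divergence form \cite[Section 8.11]{gt} gives $\bbeta\in C^\alpha_{loc}$. The next lemma shows that the dual operator $\bbeta\cdot\nabla$ produces a smoother result on certain test functions.

\begin{lemma}\label{lem:double}
Let $B\Subset\Omega$ be a ball, and let $Y\in C^{1,\alpha}(\overline B)$ satisfy $\nabla\cdot(a^{-1}\nabla Y)=0$. Then $\bbeta\cdot\nabla Y\in C^{2\alpha}_{loc}(B)$.
\end{lemma}

\begin{proof}
Put $F=\nabla Y$, $J=a\bbeta$, $H=a^{-1}F$, and $p=\bbeta\cdot F$. For a matrix field $M$, write ${\cal D}M=\sum_{i,j}\partial_i\partial_jM_{ij}$. Fix $z\in B$, and let a prime denote subtraction of the value at $z$. Since $\bbeta$ and $F$ are gradients,
$$
\Delta p-{\cal D}(\bbeta\otimes F)=\Delta(\bbeta'\cdot F')-{\cal D}(\bbeta'\otimes F').
$$
Since $\nabla\cdot J=-f$ and $\nabla\cdot H=0$,
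$$
{\cal D}(J\otimes H)={\cal D}(J'\otimes H')-\nabla\cdot(fH(z)).
$$
Now $J\otimes H=\bbeta\otimes F$. Adding the two identities therefore gives
$$
\Delta p={\cal D}M_z-\nabla\cdot(fH(z)),\qquad |M_z(x)|\le C|x-z|^{2\alpha}.
$$

Let $B_r(z)\subset B$. By Plancherel's theorem, $w_1=\Delta^{-1}{\cal D}(1_{B_r(z)}M_z)$ has $L^2$ norm at most $Cr^{d/2+2\alpha}$. The solution $w_2\in H^1_0(B_r(z))$ of $\Delta w_2=-\nabla\cdot(fH(z))$ has $L^2$ norm at most $Cr^{d/2+1}$. The function $p-w_1-w_2$ is harmonic in $B_r(z)$. Hence the root mean square oscillation $\omega(r)$ of $p$ on $B_r(z)$ satisfies
$$
\omega(\kappa r)\le C\kappa\,\omega(r)+C\kappa^{-d/2}r^{2\alpha},\qquad 0<\kappa<1 .
$$
Because $2\alpha<1$, iteration with a small fixed $\kappa$ gives $\omega(r)\le Cr^{2\alpha}$, locally uniformly in $z$. This is Campanato's characterization of $C^{2\alpha}$.
\end{proof}

\begin{theorem}\label{thm:holder}
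Let $\Omega\subset\R^d$ be a bounded open set, $f\in L^\infty(\Omega)$, and $\alpha>1/4$. If $a,b\in\A\cap C^\alpha_{loc}(\Omega)$ and $u_a=u_b$, then $a=b$ a.e.\ on $\{f\ne0\}$.
\end{theorem}

\begin{proof}
We may assume $\alpha<1/2$. On a ball $B$ of small radius $r$ about a given point, solve $\nabla\cdot(a^{-1}\nabla Y_k)=0$ with $Y_k=x_k$ on $\partial B$, for $k=1,\dots,d$. Rescaling and Schauder's estimate give $|DY-I|\le Cr^\alpha$. So $Y$ is a $C^{1,\alpha}$ diffeomorphism of $B$ onto its image. On $Y(B)$ define
$$
V=(DY\bbeta)\circ Y^{-1},\qquad (U_1,U_2,g)=\frac{(a,b,f)}{\det DY}\circ Y^{-1}.
$$
Test functions of the form $\sigma\circ Y$ in \eqref{primal} give $\nabla\cdot(U_iV)=-g$ for $i=1,2$. Locally, $U=(U_1,U_2)\in C^\alpha$, and $V\in C^{2\alpha}$ by Lemma \ref{lem:double}.

Let a superscript $\ell$ denote mollification at scale $\ell$. The commutators $T_i=(U_iV)^\ell-U_i^\ell V^\ell$ are unchanged when constants are subtracted from $U_i$ and $V$. On compact sets we thus have
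$$
|T_i|\le C\ell^{3\alpha},\qquad|\nabla U^\ell|\le C\ell^{\alpha-1}.
$$
For $\varepsilon>0$, let $\Theta(s_1,s_2)=((s_1-s_2)^2+\varepsilon^2s_1^2)^{1/2}$. This function is smooth for $s_1>0$ and homogeneous of degree one. Euler's identity gives
$$
\nabla\cdot(\Theta(U^\ell)V^\ell)=\sum_i\partial_i\Theta(U^\ell)\,\nabla\cdot(U_i^\ell V^\ell)=-\sum_i\partial_i\Theta(U^\ell)\,(g^\ell+\nabla\cdot T_i).
$$
Against a test function, after integration by parts, the terms with $T_i$ are $O(\ell^{4\alpha-1})$. They vanish as $\ell\to0$. Returning to the variable $x$ and using homogeneity, we find
$$
\nabla\cdot(\Theta(a,b)\bbeta)=-\frac{\varepsilon^2a}{\Theta(a,b)}f\qquad\text{in }B .
$$
The right-hand side is bounded by $\varepsilon|f|$. Letting $\varepsilon\to0$ gives \eqref{renorm}, and Lemma \ref{lem:red} applies.
\end{proof}

\section{Some Technical Estimates}\label{sec:tech}
In this section and the next, $d\ge3$, $\Omega$ is a bounded smooth domain, and $f\in C^\infty(\overline\Omega)$ is positive. We begin with a background solution that is flat somewhere.

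\begin{lemma}\label{lem:back}
For every $\varepsilon\in(0,1)$ there is a solution $(a_*,u_*)$ of \eqref{model}, smooth on $\overline\Omega$, such that $|a_*-1|\le\varepsilon/2$ and $u_*$ is affine and nonconstant on some ball.
\end{lemma}

\begin{proof}
Let $-\Delta w=f$ with $w=0$ on $\partial\Omega$. By Hopf's lemma, $\nabla w\ne0$ on a collar $N=\{0\le w\le s_0\}$. Let $x_0$ be an interior point of $N$, and let $w_1$ be the first-order Taylor polynomial of $w$ at $x_0$. Take $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and set
$$
u_*=w+\chi((x-x_0)/r)\,(w_1-w).
$$
Then $|\nabla(u_*-w)|\le Cr$ and $|D^2u_*|\le C$. For small $r$, the integral curves of $-\nabla u_*$ foliate $N$ and run from $\{w=s_0\}$ to $\partial\Omega$ in bounded time. Each spends time $O(r)$ in $B_r(x_0)$. Along these curves solve
$$
\nabla u_*\cdot\nabla c+c\,\Delta u_*=-\Delta(u_*-w),\qquad c=0\ \text{ on }\{w=s_0\}.
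$$
The right-hand side is bounded and supported in $B_r(x_0)$. So $c=O(r)$, and $c$ vanishes near $\{w=s_0\}$. Extend $c$ by zero and take $a_*=1+c$.
\end{proof}

Write $x=(t,y)\in\R\times\R^n$ with $n=d-1\ge2$. From now on, balls $B_L$ lie in $\R^n$, and $\partial_i=\partial/\partial y_i$. After a rigid motion, a dilation, and multiplication of $u_*$ and $f$ by constants, we may assume that
\begin{equation}\label{flat}
\nabla u_*=\nabla t,\qquad\partial_ta_*=-f\qquad\text{near }[-1,1]\times\overline{B_2}\subset\Omega .
\end{equation}
We regard $t$ as time. For a smooth function $F$ of $y$, define
$$
[F]_\mu=\max_{1\le j\le4}\mu^{-j}\|D^jF\|_\infty,\qquad
\tb F\tb_L=\inf\{\|R\|_\infty:\ R\in C_c^\infty(B_L)^n,\ \nabla\cdot R=F\},
$$
where $\|D^jF\|_\infty$ is the largest supremum of a partial derivative of order $j$.

The construction involves a large integer $P$. In Sections \ref{sec:tech} and \ref{sec:counter}, constants $C$ from here on depend only on $n$. Constants $C_*$ may also depend on $P$ and $a_*$.

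\begin{lemma}\label{lem:split}
Let $w\in C_c^\infty(B_L)$ satisfy $[w]_\mu\le2r$ and $\tb w\tb_L\le r/\mu$. Then $\|w\|_\infty\le Cr$, and $w=\sum_{i=1}^n\partial_iR_i$ with $R_i\in C_c^\infty(B_{L+n/\mu})$ and
$$
\mu\|R_i\|_\infty+\mu[R_i]_\mu+[\partial_iR_i]_\mu\le Cr .
$$
\end{lemma}

\begin{proof}
Write $w=\nabla\cdot R^0$ with $R^0\in C_c^\infty(B_L)^n$ and $\|R^0\|_\infty\le2r/\mu$. Let $S_i$ be mollification in the single variable $y_i$ at scale $1/\mu$, and let $S=S_1\cdots S_n$. Then
$$
\|w\|_\infty\le\|S\nabla\cdot R^0\|_\infty+\|w-Sw\|_\infty\le Cr .
$$
We have $I-S_i=\partial_iT_i$, where $T_i$ is convolution in $y_i$ with a function bounded by $1$ and supported in $[-1/\mu,1/\mu]$. Set
$$
R_i=SR^0_i+S_1\cdots S_{i-1}T_iw .
$$
The sum $\sum_i\partial_iR_i$ telescopes to $w$. For the estimates, let derivatives fall on the kernel in the first term and on $w$ in the second. For $\partial_iR_i$, use $\partial_iT_i=I-S_i$ first.
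\end{proof}

For indices $i\ne k$ and a frequency $\nu$, introduce the shear
\begin{equation}\label{shear}
\Sigma(y)=y+\Xi\cos(\nu y_k)\,\be_i,\qquad\Xi=P^3/\nu .
\end{equation}
This is the place where $d\ge3$ is needed. A small oscillation, added before shearing, can produce a prescribed mean flux.

\begin{lemma}\label{lem:shear}
Let $\nu=P^4\mu$ and $L'=L+4/\mu$. Let $\rho,R\in C_c^\infty(B_L)$ be scalar functions with $[\rho]_\mu+\mu\|R\|_\infty+\mu[R]_\mu\le r$. Then there is $\rin\in C_c^\infty(B_{L'})$ such that, with $\rsh=\rin\circ\Sigma^{-1}$,
\begin{align}
\|\rin-\rho\|_\infty+[\rin]_\nu+[\rsh]_\nu&\le Cr/P,\label{sh1}\\
\tb\rin-\rho\tb_{L'}+\tb\rsh-\rho-P^{-2}\partial_iR\tb_{L'}&\le Cr/(P\nu).\label{sh2}
\end{align}
\end{lemma}

\begin{proof}
Note that $\Xi=1/(P\mu)$. For $m=0,1$, set
$$
\K_mF(y)=\frac1\pi\int_0^{2\pi}\!\!\int_0^1\cos^{m+1}\theta\ F(y-s\Xi\cos\theta\,\be_i)\,ds\,d\theta .
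$$
These convolution operators are bounded in the supremum norm. The kernel of $\K_0$ has mass zero, and that of $\K_1$ is an even probability measure. Hence
$$
\|\K_0F\|_\infty\le C\Xi\|DF\|_\infty,\qquad\|(I-\K_1)F\|_\infty\le C\Xi^2\|D^2F\|_\infty .
$$
Put $g_1=-\K_0\rho-2P^{-2}\Xi^{-1}R$. Then $\|D^jg_1\|_\infty\le Cr\mu^j/P$ for $0\le j\le3$, and $\|D^4g_1\|_\infty\le Cr\mu^4$. Let $g$ be the mollification of $(2I-\K_1)g_1$ at scale $1/\nu$. It satisfies
\begin{equation}\label{gb}
\|Dg\|_\infty\le Cr\mu/P,\qquad\Xi^j\nu^{-l}\|D^{j+l}g\|_\infty\le Cr/P\quad(0\le j\le4,\ 0\le l\le5).
\end{equation}
Since $\K_1(2I-\K_1)=I-(I-\K_1)^2$, we also have
\begin{equation}\label{gerr}
\|\K_1g-g_1\|_\infty\le C\Xi^4\|D^4g_1\|_\infty+C\nu^{-1}\|Dg_1\|_\infty\le CrP^{-4}.
\end{equation}
Define
$$
\rin=\rho+\nu^{-1}\partial_k\bigl(g\sin(\nu y_k)\bigr).
$$
The bounds on $\rin$ in \eqref{sh1}--\eqref{sh2} follow from \eqref{gb}. So does the bound on $[\rsh]_\nu$, by the chain rule. Indeed, each derivative of the phase $\nu y_k$ costs a factor $\nu$, each derivative of $\rho$ or $g$ created by the displacement comes with a factor $\Xi$, and $\Xi^j\|D^j\rho\|_\infty\le r/P$ for $1\le j\le4$.

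For the last bound, write $\rsh-\rin=\partial_iH_0$, where
$$
H_0(y)=-\Xi\cos(\nu y_k)\int_0^1\rin\bigl(y-s\Xi\cos(\nu y_k)\be_i\bigr)\,ds .
$$
The function $H_0(y)$ differs by at most $\Xi\nu^{-1}\|Dg\|_\infty\le Cr/(P\nu)$ from $H(y,\nu y_k)$, where
$$
H(y,\theta)=-\Xi\cos\theta\int_0^1(\rho+g\cos\theta)(y-s\Xi\cos\theta\,\be_i)\,ds .
$$
The mean of $H$ in $\theta$ is $\bar H=-\frac\Xi2(\K_0\rho+\K_1g)$. By \eqref{gerr},
$$
\|\bar H-P^{-2}R\|_\infty\le C\Xi rP^{-4}=Cr/(P\nu).
$$
Finally, $G(y,\theta)=\int_0^\theta(H-\bar H)\,d\theta'$ is periodic in $\theta$, and $|\nabla_yG|\le C\Xi r\mu=Cr/P$. Since $i\ne k$,
\begin{equation}\label{ibp}
\partial_i\bigl[(H-\bar H)(y,\nu y_k)\bigr]=\nu^{-1}\partial_k\bigl[G_{y_i}(y,\nu y_k)\bigr]-\nu^{-1}\partial_i\bigl[G_{y_k}(y,\nu y_k)\bigr].
\end{equation}
This is the divergence of a field bounded by $Cr/(P\nu)$. All supports have grown by at most $3\Xi+1/\nu\le4/\mu$, and \eqref{sh2} follows.
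\end{proof}

Next, the shear is realized approximately by the gradient lines of a corrugated potential. A corrugation of slope $\eta$ causes a mean drift of order $\eta^2$.

\begin{lemma}\label{lem:gap}
Let $[t_0,t_1]\subset[-1,1]$ have length $\tau$, and let $1\le L\le2-\tau$. Put $\eta=(\nu\tau)^{-1/2}$. Assume that $\tau\le\eta^2$ and that $\eta$ is sufficiently small, depending on $n$ and $P$. There is $U\in C_c^\infty((t_0,t_1)\times B_{L+\tau})$ with
\begin{equation}\label{gap0}
\|\nabla U\|_\infty+\nu^{-1}\|D^2U\|_\infty\le C_*\eta
\end{equation}
that has the following property. Let $\rin\in C_c^\infty(B_L)$ and $\rsh=\rin\circ\Sigma^{-1}$ satisfy $\|\rin\|_\infty\le1$ and $[\rin]_\nu,[\rsh]_\nu\le r\le1$. Then there is a smooth $\rho$, compactly supported in $[t_0,t_1]\times B_{L+\tau}$, with $\rho(t_0)=\rin$, such that
$$
u=u_*+U,\qquad a=(a_*+\rho)/\partial_tu
$$
solve $-\nabla\cdot(a\nabla u)=f$ in $(t_0,t_1)\times B_2$. Moreover, with $\rout=\rho(t_1)$,
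\begin{gather}
\|\rho-\rin\|_\infty+\nu^{-1}\|\nabla_{t,y}\rho\|_\infty\le C_*(r+\eta),\label{gap1}\\
[\rout]_\nu\le r+C_*\eta,\qquad\tb\rout-\rsh\tb_{L+\tau}\le C_*\eta/\nu .\label{gap2}
\end{gather}
\end{lemma}

\begin{proof}
{\em Step 1: the potential.} Use the variables $z=\nu y$, $s=\nu(t-t_0)$, and $\xi=\eta^2s\in[0,1]$. In this proof, $O(\delta)$ denotes a function that is bounded by $C_*\delta$ together with its $z$-derivatives up to any fixed order.

Take $\zeta\in C_c^\infty(B_{L+\tau})$ equal to $1$ on $B_L$, whose derivatives of order $j$ are of size $\tau^{-j}$. Then $\nabla_z\zeta=O(\eta^2)$. Take $\chi_1,\chi_2\in C_c^\infty(0,1)$ with disjoint supports and $\int\chi_1^2=\int\chi_2^2=\frac87P^3$. Define
\begin{gather*}
\phi(\xi,s,z)=\chi_1(\xi)\cos\frac{z_k}2\,\cos(s-z_i)+\chi_2(\xi)\sin\frac{z_k}2\,\cos(s+z_i),\\
U=\eta\nu^{-1}\zeta\,\phi(\eta^2s,s,z).
\end{gather*}
This satisfies \eqref{gap0} and does not depend on $\rin$. In terms of $m=a\,\partial_tu$ and $v=\nabla_yu/\partial_tu$, and by \eqref{flat}, the equation to be solved is
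\begin{equation}\label{cont}
\partial_tm+\nabla_y\cdot(mv)=\partial_ta_*,\qquad m(t_0)=a_*(t_0)+\rin .
\end{equation}
Let $m$ be its solution and put $\rho=m-a_*$. Then $\rho$ vanishes for $y$ outside the support of $\zeta$.

{\em Step 2: the flow.} In this step $\nabla=\nabla_z$, and $\phi_s$ is the derivative at fixed $\xi$. The characteristics of \eqref{cont} satisfy
$$
\frac{dz}{ds}=\eta\zeta\nabla\phi-\eta^2\zeta^2\phi_s\nabla\phi+O(\eta^3).
$$
We apply second-order averaging. Put
$$
W=-\phi_s\nabla\phi-(\nabla\phi_s\cdot\nabla)\nabla\phi .
$$
Let $\bar W$ be its mean in $s$, and let $W_1=\int_0^s(W-\bar W)\,ds'$ at fixed $(\xi,z)$. The function $W_1$ is periodic in $s$. Substitute
$$
z=\bar z-\eta\zeta\nabla\phi_s+\eta^2\zeta^2W_1,
$$
with the right-hand side evaluated at $\bar z$. Since $\phi_{ss}=-\phi$, the terms of order $\eta$ cancel, and
\begin{equation}\label{avg}
\frac{d\bar z}{d\xi}=\zeta^2\bar W+O(\eta),\qquad0\le\xi\le1 .
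\end{equation}
For $\phi=p(z_k)\cos(s\mp z_i)$, the two terms of $W$ have means $\pm\frac12p^2\be_i$ and $\pm\frac12(p^2+p'^2)\be_i$. Thus $\bar W=w(\xi,z_k)\be_i$, where
$$
w=\chi_1^2\Bigl(\cos^2\frac{z_k}2+\frac18\sin^2\frac{z_k}2\Bigr)-\chi_2^2\Bigl(\sin^2\frac{z_k}2+\frac18\cos^2\frac{z_k}2\Bigr),\qquad\int_0^1w\,d\xi=P^3\cos z_k .
$$
Apply Gronwall's inequality to \eqref{avg} and to its derivatives with respect to the initial point. It shows that the flow $X_t$ of $v$ from time $t_0$ has, in the variable $z$, the form
\begin{equation}\label{flow}
z\mapsto z+\zeta^2\Bigl(\int_0^\xi w(\xi',z_k)\,d\xi'\Bigr)\be_i+O(\eta).
\end{equation}
In particular, $X_t^{\pm1}-{\rm id}=O(1)$ in the variable $z$, and $\det DX_t=1+O(\eta)$. Furthermore, $X_{t_1}=\Psi\circ\Phi$, where
$$
\Phi(y)=y+\zeta^2\,\Xi\cos(\nu y_k)\be_i
$$
and $\Psi={\rm id}+O(\eta)$ in the variable $z$. All these diffeomorphisms are the identity outside the support of $\zeta$.

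{\em Step 3: derivative bounds.} Write $X_\#F=(F/\det DX)\circ X^{-1}$. Duhamel's formula reads
\begin{equation}\label{duhamel}
m(t)=(X_t)_\#\bigl(a_*(t_0)+\rin\bigr)+\int_{t_0}^t(X_t\circ X_{t'}^{-1})_\#\partial_ta_*(t')\,dt' .
\end{equation}
We have $\nabla_za_*=O(1/\nu)$ and $1/\nu\le\tau\le\eta$. So \eqref{flow} gives $\rho(t)=(X_t)_\#\rin+O(\eta)$. Together with $\partial_t\rho=-\nabla_y\cdot(mv)$ and $v=O(\eta)$, this proves \eqref{gap1}. Since $\Phi=\Sigma$ on the support of $\rin$, we have $\Phi_\#\rin=\rsh$. Hence $\rout=\Psi_\#\rsh+O(\eta)$, which gives the first bound in \eqref{gap2}.

{\em Step 4: the flux bound.} For a smooth path of diffeomorphisms $Y_\theta$,
\begin{equation}\label{homot}
(Y_1)_\#F-(Y_0)_\#F=-\nabla\cdot\int_0^1(Y_\theta)_\#(F\,\partial_\theta Y_\theta)\,d\theta .
\end{equation}
With $F=\Phi_\#(a_*(t_0)+\rin)$, formula \eqref{duhamel} gives $\rout-\rsh=I_1+I_2+I_3$, where
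\begin{gather*}
I_1=\Psi_\#F-F,\qquad I_2=\Phi_\#a_*(t_0)-a_*(t_0),\\
I_3=\int_{t_0}^{t_1}\bigl[(X_{t_1}\circ X_t^{-1})_\#\partial_ta_*(t)-\partial_ta_*(t)\bigr]dt .
\end{gather*}
For $I_1$, use \eqref{homot} along the segment from ${\rm id}$ to $\Psi$. This gives $\tb I_1\tb_{L+\tau}\le C_*\eta/\nu$.

For $I_2$, use the segment from ${\rm id}$ to $\Phi$. Its maps preserve $y_k$, move points by at most $C_*/\nu$, and have Jacobian $1+O(\eta^2)$. The function $G=\Xi\zeta^2a_*(t_0)$ satisfies $|G|\le C_*/\nu$ and $|\nabla_yG|\le C_*\eta^2$. So the field in \eqref{homot} differs from $G\cos(\nu y_k)\be_i$ by at most $C_*\eta^2/\nu$. As in \eqref{ibp},
$$
\partial_i(G\cos\nu y_k)=\nu^{-1}\partial_k(\partial_iG\,\sin\nu y_k)-\nu^{-1}\partial_i(\partial_kG\,\sin\nu y_k).
$$
Thus $\tb I_2\tb_{L+\tau}\le C_*\eta^2/\nu$.

For $I_3$, use the flow itself as the path. Since $|v|\le C_*\eta$, we get $\tb I_3\tb_{L+\tau}\le C_*\eta\tau^2$. Finally, $\tau^2=\tau/(\nu\eta^2)\le1/\nu$, and \eqref{gap2} follows.
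\end{proof}

\section{Non-Uniqueness in Three and More Dimensions}\label{sec:counter}
The lemmas of Section \ref{sec:tech} will now be iterated on nested time intervals.

\begin{theorem}\label{thm:counter}
Let $d\ge3$, let $\Omega\subset\R^d$ be a bounded smooth domain, and let $f\in C^\infty(\overline\Omega)$ be positive. For every $\alpha\in(0,1/4)$ and $\varepsilon\in(0,1)$, there is $u\in C^{1,\alpha}(\overline\Omega)\cap H^1_0(\Omega)$ such that the convex set
$$
\{a\in C^\alpha(\overline\Omega):\ \|a-1\|_\infty\le\varepsilon,\ u_a=u\}
$$
is infinite-dimensional. In particular, by scaling, $a\mapsto u_a$ is not injective on $\A\cap C^\alpha(\overline\Omega)$ for any $a_-<a_+$.
\end{theorem}

\begin{proof}
{\em Step 1: parameters.} Take $(a_*,u_*)$ from Lemma \ref{lem:back}, normalized as in \eqref{flat}. Let $C_0\ge2n$ be a constant depending only on $n$, to be fixed in Step 2. For an integer $P>C_0$, set
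$$
\mu_q=P^{4q},\qquad\tau_q=(2nP^2+1)^{-q},\qquad r_q=(C_0/P)^q,\qquad\eta_q=(\mu_q\tau_q)^{-1/2}.
$$
Then
\begin{equation}\label{par}
r_q=\mu_q^{-\gamma}\ \text{ with }\ \gamma=\frac14-\frac{\log C_0}{4\log P},\qquad\tau_q\le\eta_q^2,\qquad\frac{\eta_q}{r_q}\le\Bigl(\frac{\sqrt{3n}}{C_0}\Bigr)^q\to0 .
\end{equation}
Fix $P$ so that $\gamma>\alpha$. The construction starts at a large level $q_0$, chosen last. Let $L_{q_0}=1$ and $L_{q+1}=L_q+2\tau_{q+1}$. For large $q_0$ and all $q\ge q_0$, we have $L_q<2$ and $(n+4)/\mu_q\le\tau_{q+1}$.

A {\em link of level $q$} is a time interval of length $\tau_q$, together with functions $\rho_-,\rho_+\in C_c^\infty(B_{L_q})$ attached to its left and right endpoints, such that
\begin{equation}\label{link}
[\rho_\pm]_{\mu_q}\le r_q,\qquad\tb\rho_+-\rho_-\tb_{L_q}\le r_q/\mu_q .
\end{equation}
Let $\rho_*=\nabla\cdot R_*$, where $R_*\in C_c^\infty(B_1)^n$ is any field with sufficiently small $C^5$ norm; in particular $\|\rho_*\|_\infty\le r_{q_0}$. Attach the functions $0,\rho_*,0$ to the times $-\tau_{q_0},0,\tau_{q_0}$. This gives two links of level $q_0$.

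{\em Step 2: refinement of a link.} Divide a link of level $q$ into $2N+1$ intervals of length $\tau_{q+1}$, where $N=nP^2$. Call the $N$ even-numbered intervals {\em gaps of level $q+1$}. We solve the equation exactly in the gaps and show that the other intervals become links.

Write $\rho_+-\rho_-=\sum_i\partial_iR_i$ by Lemma \ref{lem:split}. Fix once and for all a list $i(1),\dots,i(N)$ in which each index occurs $P^2$ times, and indices $k(l)\ne i(l)$. Put
$$
\rho_0=\rho_-,\qquad\rho_l=\rho_{l-1}+P^{-2}\partial_{i(l)}R_{i(l)},\qquad1\le l\le N .
$$
Then $\rho_N=\rho_+$ and $\|\rho_l-\rho_-\|_\infty+[\rho_l]_{\mu_q}\le Cr_q$.

Apply Lemma \ref{lem:shear} to $\rho_{l-1}$ and $R_{i(l)}$, with $\nu=\mu_{q+1}$ and the indices $i(l),k(l)$. It yields $\rin_l$, supported in $B_{L_q+\tau_{q+1}}$, and $\rsh_l$. The right-hand sides of \eqref{sh1} and \eqref{sh2} are at most $C_1r_q/P$ and $C_1r_q/(P\nu)$, where $C_1$ depends only on $n$. Choose $C_0=\max\{4C_1,2n\}$. Then
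$$
[\rin_l]_\nu+[\rsh_l]_\nu\le\frac{r_{q+1}}4,\qquad\tb\rin_l-\rho_{l-1}\tb_{L_{q+1}}+\tb\rsh_l-\rho_l\tb_{L_{q+1}}\le\frac{r_{q+1}}{4\nu}.
$$

In the $l$th gap, apply Lemma \ref{lem:gap} with $L=L_q+\tau_{q+1}$ and initial value $\rin_l$. The hypothesis $\|\rin_l\|_\infty\le1$ is checked at the end of this step. By \eqref{par}, $C_*\eta_{q+1}\le r_{q+1}/4$ when $q_0$ is large. So the final value satisfies
$$
[\rout_l]_\nu\le\frac{r_{q+1}}2,\qquad\tb\rout_l-\rho_l\tb_{L_{q+1}}\le\frac{r_{q+1}}{2\nu}.
$$
Also $[\rho_\pm]_\nu\le P^{-4}r_q\le r_{q+1}$. The odd-numbered intervals carry the pairs
$$
(\rho_-,\rin_1),\qquad(\rout_l,\rin_{l+1})\quad(1\le l<N),\qquad(\rout_N,\rho_+).
$$
By the triangle inequality, each of them is a link of level $q+1$.

By \eqref{sh1} and \eqref{gap1}, the new endpoint functions and the solutions in the gaps stay within $C_*r_q$ of $\rho_-$ in the supremum norm. Inductively, they are bounded by $C_*\sum_{p\ge q_0}r_p$. This is less than $1$ for large $q_0$, so the refinement can be repeated indefinitely.

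{\em Step 3: approximate solutions.} Let $U^{(q)}$ be the sum of the functions $U$ of Lemma \ref{lem:gap} over all gaps of level at most $q$. Define $\rho^{(q)}$ as the solution $\rho$ in each of these gaps, as the linear interpolant in $t$ of $\rho_\pm$ on each link of level $q$, and as zero for $|t|\ge\tau_{q_0}$. Both functions are continuous and compactly supported in $(-1,1)\times B_2$. Put
$$
u^{(q)}=u_*+U^{(q)},\qquad a^{(q)}=\frac{a_*+\rho^{(q)}}{1+\partial_tU^{(q)}} .
$$
The flux $a^{(q)}\nabla u^{(q)}$ is continuous, and the equation holds exactly outside the links. On a link, $U^{(q)}=0$, and the residual is $(\rho_+-\rho_-)/\tau_q$. Hence \eqref{link} gives
\begin{equation}\label{resid}
\bigl|(a^{(q)}\nabla u^{(q)},\nabla\sigma)-(f,\sigma)\bigr|\le\frac{r_q}{\mu_q\tau_q}\|\nabla\sigma\|_{L^1(\Omega)},\qquad\forall\sigma\in C_c^\infty(\Omega).
\end{equation}

{\em Step 4: passage to the limit.} Let $Z^{(q)}=(a^{(q)},\nabla u^{(q)})$. On a link, Lemma \ref{lem:split} gives $|\partial_t\rho^{(q)}|\le Cr_q/\tau_q\le Cr_q\mu_q$. The sequence $r_q\mu_q$ is increasing. So \eqref{gap0}, \eqref{gap1}, \eqref{link}, and Step 2 imply
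$$
\|Z^{(q+1)}-Z^{(q)}\|_\infty\le C_*r_q,\qquad\|\nabla Z^{(q)}\|_\infty\le C_*r_q\mu_q .
$$
By interpolation, $\|Z^{(q+1)}-Z^{(q)}\|_{C^\alpha}\le C_*\mu_q^{\alpha-\gamma}$, which is summable. Therefore $a^{(q)}\to a$ in $C^\alpha(\overline\Omega)$ and $u^{(q)}\to u$ in $C^{1,\alpha}(\overline\Omega)$. For large $q_0$ we have $\|a-a_*\|_\infty\le\varepsilon/2$. Since $u=u_*$ near $\partial\Omega$, \eqref{resid} shows that $u=u_a$.

The gaps and the functions $U$ do not depend on $\rho_*$, so neither does $u$. On the other hand, $t=0$ is an endpoint of links at every level, so that
$$
a(0,y)=a_*(0,y)+\rho_*(y),\qquad y\in B_2 .
$$
As $R_*$ varies, we obtain an infinite-dimensional family of coefficients with the same solution $u$.
\end{proof}

\section{Primal-Dual Algorithm and Its Convergence}\label{sec:alg}
We return to a general bounded open set and $f\in L^2(\Omega)$. Let $W_h\subset H^1_0(\Omega)$ be finite-dimensional spaces such that $\inf_{\sigma_h\in W_h}\|\nabla(\sigma-\sigma_h)\|\to0$ as $h\to0$ for every $\sigma\in H^1_0(\Omega)$. Let $a\in\A$ and $\bbeta=\nabla u_a$. Suppose that a measurement $\bbeta_h$ with $\|\bbeta_h-\bbeta\|\le\delta_h$ is available. Denote by $\Pi$ the projection of $\R$ onto $[a_-,a_+]$, and let $\kappa_h>0$. As in \cite{ww}, the primal equation is stabilized through the dual variable.

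\begin{algorithm}
Find $(a_h;\lambda_h)\in\A\times W_h$ satisfying
\begin{align}
\kappa_h(\nabla\lambda_h,\nabla\sigma)+(a_h,\bbeta_h\cdot\nabla\sigma)&=(f,\sigma),\qquad\forall\sigma\in W_h,\label{alg1}\\
a_h&=\Pi(\bbeta_h\cdot\nabla\lambda_h).\label{alg2}
\end{align}
\end{algorithm}

For linear elements and piecewise constant $\bbeta_h$, the function $a_h$ is piecewise constant. The convergence proof is the usual one for Tikhonov regularization \cite{ehn}; the new input is uniqueness.

\begin{theorem}\label{thm:conv}
The scheme \eqref{alg1}--\eqref{alg2} has exactly one solution. Assume that $\kappa_h\to0$ and $\delta_h^2/\kappa_h\to0$, and that no other $b\in\A$ has $u_b=u_a$. Then $\|a_h-a\|\to0$. The assumption on $a$ holds for every $a\in\A$ if $d=2$ and $f\ne0$ a.e.
\end{theorem}

\begin{proof}
A primitive $\Pi_1$ of $\Pi$ is convex and Lipschitz. The scheme is the Euler equation on $W_h$ of the strictly convex, coercive functional
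$$
\tfrac12\kappa_h\|\nabla\sigma\|^2+(\Pi_1(\bbeta_h\cdot\nabla\sigma),1)-(f,\sigma).
$$
It is therefore uniquely solvable.

Subtract \eqref{primal} from \eqref{alg1}, with $\sigma=\lambda_h$, to get
$$
\kappa_h\|\nabla\lambda_h\|^2+(a_h-a,\bbeta_h\cdot\nabla\lambda_h)=(a,(\bbeta-\bbeta_h)\cdot\nabla\lambda_h).
$$
By \eqref{alg2}, $(a_h-a,\bbeta_h\cdot\nabla\lambda_h-a_h)\ge0$. Hence
\begin{equation}\label{energy}
\tfrac12\kappa_h\|\nabla\lambda_h\|^2+(a_h-a,a_h)\le\frac{a_+^2\delta_h^2}{2\kappa_h}.
\end{equation}
In particular, $\kappa_h\|\nabla\lambda_h\|\to0$. Passing to the limit in \eqref{alg1} shows that every weak-$*$ limit point $b\in\A$ of $a_h$ solves \eqref{primal}, and so equals $a$. Finally,
$$
\|a_h-a\|^2=(a_h-a,a_h)-(a_h-a,a),
$$
which tends to zero by \eqref{energy} and the weak convergence. The last assertion is Theorem \ref{thm:2d}.
\end{proof}

For $d\ge3$, Theorem \ref{thm:counter} shows that no method based on $u$ and $f$ can recover every coefficient in $\A$, even from exact data.

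\end{document}
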